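\documentclass[11pt,a4paper]{article}
\usepackage[UKenglish]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\Pk}{\mathcal P}
\newcommand{\D}{\mathcal D}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cn}[1]{\lVert #1\rVert_{\mathrm{coef}}}

\title{Two-dimensional spin $O(N)$ model at low temperature: Order up to Polyakov's scale and Freezing of block spins}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Polyakov predicted that for $N\geq3$ the spin $O(N)$ model on $\Z^2$ at inverse temperature $\beta$ has correlation length $\exp((\frac{2\pi}{N-2}+o(1))\beta)$. We prove the lower bound, with this constant, for every $N\geq3$. In fact, for each $s<\frac{2\pi}{N-2}$ the two-point function stays above a positive constant up to distance $e^{s\beta}$. More generally, let the spins take values in a compact manifold with non-negative sectional curvature and Ricci curvature at most $\kappa$. We show that block spins, defined by repeated averaging and projection, freeze at every scale $e^{s\beta}$ with $s<2\pi/\kappa$. This bounds the mass gap of the principal chiral and $\mathbb{CP}^{k-1}$ models from above with the exponent predicted by asymptotic freedom. The proof uses no expansion: it rests on a Gaussian domination inequality for nonlinear observables.
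\end{abstract}

\section{Introduction}

The spin $O(N)$ model on $\Z^2$ places a unit vector $\sigma_x\in\mathbb S^{N-1}$ at each site, with weight $\exp(\beta\sum_{\{x,y\}}\sigma_x\cdot\sigma_y)$, the sum running over edges. For $N\geq2$ there is no long-range order. At low temperature, however, the spins remain aligned over very large distances, and the basic quantitative question is how large these distances are.

For $N\geq3$, Polyakov \cite{Pol} answered this question by a one-loop computation; see also \cite{BZ}. Viewed at distance $r$, the system should resemble the same model at inverse temperature
\begin{equation}\label{eq:running}
\beta-\frac{N-2}{2\pi}\log r .
\end{equation}
This behaviour is known as asymptotic freedom. It predicts that order survives up to $r\approx e^{2\pi\beta/(N-2)}$ and that correlations decay exponentially beyond. For other target manifolds, $N-2$ is replaced by the Ricci curvature \cite{Fri}.

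Exponential decay at all temperatures was recently proved by OpenAI \cite{OAI} and by Ding, Huang and Yang \cite{DHY}. For $N\geq4$, Pei \cite{Pei} obtains decay on the scale $e^{(\pi+o(1))\beta}$. These results bound the correlation length from above. In the other direction, the infrared bound of Fr\"ohlich, Simon and Spencer \cite{FSS} gives order up to $e^{(2\pi/N-o(1))\beta}$. That bound compares the spins with a vector-valued Gaussian free field (GFF) at the bare temperature, so it does not detect the flow \eqref{eq:running}. Kupiainen's expansion \cite{Kup} applies when $N$ is large depending on the temperature. We believe that other preprints in the collection containing \cite{OAI} treat $N=3$ and $N=4$ by renormalisation-group expansions, with finer conclusions. We have not been able to consult them, and we claim no priority for these two values.

Our starting point is the work of Korzhenkova and Sep\'ulveda \cite{KS}. They approach the low-temperature model through a GFF conditioned to avoid a ball, and show that the spins of the conditioned massless field freeze at mesoscopic scales. The objective of this paper is to prove that in the spin model itself, for every $N\geq3$, block spins freeze and order persists at all scales below Polyakov's.

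\subsection*{Overview of main results}
\subsection{Spin $O(N)$ model}

A \emph{periodic state} is a subsequential weak limit of the model on tori of even side length. Given such a state, with expectation $\E$, set
\[
G(x):=\E[\sigma_0\cdot\sigma_x],\qquad \xi^{-1}:=-\lim_{t\to\infty}t^{-1}\log G(0,t).
\]

\begin{theorem}[Order up to Polyakov's scale]\label{thm:order}
Let $N\geq3$ and $0<s<\frac{2\pi}{N-2}$. There exist $c>0$ and $\beta_0<\infty$, depending only on $N$ and $s$, such that for all $\beta\geq\beta_0$ and every periodic state,
\[
G(x)\geq c\qquad\text{whenever }|x|\leq e^{s\beta}.
\]
Moreover, for any choice of periodic states,
\[
\liminf_{\beta\to\infty}\frac{\log\xi}{\beta}\geq\frac{2\pi}{N-2}.
\]
\end{theorem}

The constant is the predicted one for every $N$, and by \cite{Pei} it cannot be improved for $N=4$. We do not prove the matching upper bound for general $N$, nor do we identify the limit of $G$ at distance $e^{s\beta}$.

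\subsection{General target manifolds}

Let $\M\subset\R^D$ be a compact smooth submanifold without boundary, and let $\varrho$ be a probability measure on $\M$. Consider the model
\begin{equation}\label{eq:model}
\exp\Big(-\frac\beta2\sum_{\{x,y\}}|\sigma_x-\sigma_y|^2\Big)\prod_x\varrho(d\sigma_x).
\end{equation}
The spin $O(N)$ model is the case of the uniform measure on $\mathbb S^{N-1}$, whose Ricci curvature is $N-2$.

Define block spins along a row as follows. Start from $X_0=\sigma_0$. To obtain $X_{j+1}$, average $n$ consecutive copies of $X_j$ and project the result back onto $\M$ (see Subsection \ref{sub:notation}). Write $\tau_x$ for the translation by $x$.

\begin{theorem}[Freezing of block spins]\label{thm:freezing}
Assume that $\M$ has non-negative sectional curvature and Ricci curvature at most $\kappa>0$. Let $0<s<2\pi/\kappa$. Fix $J\in\mathbb N$ sufficiently large, and set $n=\lceil e^{s\beta/J}\rceil$ and $L=n^J\geq e^{s\beta}$. Then, as $\beta\to\infty$, for any choice of periodic states,
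\[
\E\big[\dist(X_J,\M)^2\big]\to0,\qquad \E\big[|X_J-\tau_xX_J|^2\big]\to0\quad\text{for }x=(L,0)\text{ and }x=(0,L).
\]
Suppose in addition that $0\notin\M$, and that $\M$ and $\varrho$ are preserved by a group of orthogonal maps with no non-zero fixed vector. Then the spectral gap of the transfer operator is $o(e^{-s\beta})$.
\end{theorem}

The principal chiral model on $SU(k)$, with edge weight $e^{\beta\operatorname{Re}\operatorname{tr}(UV^*)}$, has $\kappa=k/2$. Its gap is therefore at most $e^{-(4\pi/k-o(1))\beta}$. The $\mathbb{CP}^{k-1}$ model, with edge weight $e^{\beta|z^*z'|^2}$ and embedding $z\mapsto zz^*-\Id/k$, has $\kappa=k$. Its gap is at most $e^{-(2\pi/k-o(1))\beta}$. Both exponents are the one-loop predictions.

The proofs never compute the law of the block spins. We follow only the size of their derivative with respect to the microscopic spins, and this size plays the role of the running temperature. There are three ingredients.
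\begin{enumerate}
\item A polynomial in the spins of one row changes from one row to the next by at most $\beta^{-1/2}$ times its gradient, up to terms of higher order (Lemma \ref{lem:domination}).
\item Suppose that the normalised squared derivative of $X_j$ is at most $\gamma$, and that $n\approx e^{\delta\beta}$. Then the empirical measure of $n$ consecutive copies of $X_j$ asymptotically satisfies a Poincar\'e inequality with constant $v=\gamma\delta/(2\pi)$ (Proposition \ref{prop:poincare}).
\item Averaging such a measure and projecting onto $\M$ multiplies the squared derivative by at most $1+\kappa v+o(v)$ (Lemma \ref{lem:geometry}).
\end{enumerate}
On the sphere, the third point has a simple explanation. Normalising the average contributes a factor $1+(N-1)v$, while the tilt of the tangent planes contributes $1-v$. Iterating gives $\gamma'=\frac{N-2}{2\pi}\gamma^2$, so that $\beta/\gamma$ follows \eqref{eq:running}. Finally, the Ising model formed by the signs of one coordinate transfers the order of $X_J$ to the spins themselves.

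Several ideas come from elsewhere. The first ingredient extends the Gaussian domination of \cite{FSS}, by means of a Fock space identity in the spirit of Newman and Shapiro \cite{NS}. Combining an infrared bound with a double-commutator bound goes back to Dyson, Lieb and Simon \cite{DLS}. Iterated barycentres are a classical way to construct manifold-valued martingales \cite{Pic}. The third ingredient is a discrete form of the Bochner formula of Eells and Sampson \cite{ES} for the harmonic map heat flow.

\subsection*{Outline}
Section \ref{sec:setup} defines the block spins and collects the consequences of reflection positivity. Section \ref{sec:fluct} bounds the fluctuations of block spins. Section \ref{sec:freezing} proves Theorem \ref{thm:freezing}, and Section \ref{sec:order} deduces Theorem \ref{thm:order}.

\section{Setup and preliminaries}\label{sec:setup}

\subsection{Notation and definitions}\label{sub:notation}

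For each $\beta\geq1$ we fix a periodic state of \eqref{eq:model}. It is invariant under translations and lattice symmetries. We write $\|\cdot\|$ for the $L^2$ norm in this state. Unless stated otherwise, limits are taken as $\beta\to\infty$, and constants $C$ do not depend on $\beta$. Inequalities between symmetric matrices are meant in the sense of quadratic forms.

Let $\Phi:\R^D\to\R^D$ be the nearest-point projection onto $\M$, multiplied by a smooth cut-off function of $\dist(\cdot,\M)$. We choose the cut-off so that $\Phi$ is smooth, has compact support, and equals the projection near $\M$. It commutes with every orthogonal map preserving $\M$. Set $\Pi(y):=D\Phi(y)D\Phi(y)^{\mathsf T}$. For $y\in\M$, this is the orthogonal projection onto the tangent space $T_y\M$.

Fix $\delta>0$, and let $n:=\lceil e^{\delta\beta}\rceil$ and $L_j:=n^j$. The \emph{block spins} are defined by
\[
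X_0:=\Phi(\sigma_0),\qquad M_{j+1}:=\frac1n\sum_{i=0}^{n-1}\tau_{(iL_j,0)}X_j,\qquad X_{j+1}:=\Phi(M_{j+1}).
\]
Thus $X_j$ is a smooth function of the variables $\sigma_z\in\R^D$, $z\in[0,L_j)\times\{0\}$. Let $\partial_zX_j$ be its Jacobian matrix with respect to $\sigma_z$, and define
\[
\Gamma_j:=L_j\sum_z(\partial_zX_j)(\partial_zX_j)^{\mathsf T}.
\]
Distinct sub-blocks involve disjoint sets of spins, so the chain rule gives
\begin{equation}\label{eq:recursion}
\Gamma_0=\Pi(\sigma_0),\qquad \Gamma_{j+1}=D\Phi(M_{j+1})\Big(\frac1n\sum_{i=0}^{n-1}\tau_{(iL_j,0)}\Gamma_j\Big)D\Phi(M_{j+1})^{\mathsf T}.
\end{equation}
For fixed $j$, both $X_j$ and $\Gamma_j$ are bounded uniformly in $\beta$.

We will approximate block spins by polynomials. For a polynomial $Q$, let $\cn{Q}$ be the sum of the absolute values of its coefficients. This norm is submultiplicative.

\begin{lemma}\label{lem:poly}
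Fix $j$. Define $\tilde X_j$ and $\tilde\Gamma_j$ as above, with a polynomial map $\tilde\Phi$ in place of $\Phi$.
\begin{enumerate}
\item[(i)] One can choose $\tilde\Phi$ so that $\tilde X_j-X_j$ and $\tilde\Gamma_j-\Gamma_j$ are as small as desired, uniformly in $n$ and in the configuration.
\item[(ii)] For fixed $\tilde\Phi$, uniformly in $n$, the degree of $\tilde X_j$ is bounded, $\cn{\tilde X_j}\leq C$, and $\cn{\partial_z\tilde X_j}\leq C/L_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), approximate $\Phi$ in $C^1$ on a large ball and use induction on $j$, together with \eqref{eq:recursion}. Statement (ii) also follows by induction: averaging does not increase $\cn{\cdot}$, and each averaging step contributes a factor $1/n$ to $\partial_z\tilde X_j$.
\end{proof}

\subsection{Reflection positivity and Gaussian domination}

Periodic states are reflection positive, both through sites and through edges. We use the following standard consequence; see \cite{FILS} and \cite[Section 5]{ADC}. There is a Hilbert space containing isometrically the square-integrable functions of the row $\Z\times\{0\}$. On it, the vertical shift acts as a self-adjoint operator $T$ with $0\leq T\leq1$, called the \emph{transfer operator}, which commutes with the unitary horizontal shifts. For functions $F,F'$ of this row and $t\in\Z$,
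\[
\E[F\,\tau_{(0,t)}F']=\langle F,T^{|t|}F'\rangle.
\]
The spectral gap is one minus the norm of $T$ on the orthogonal complement of the constants.

Fix an integer $L\geq1$. For a bounded real observable $Y$, write $Y(x,t):=\tau_{(Lx,Lt)}Y$ and $Y(x):=Y(x,0)$. Let $S_Y$ be the spectral measure of this stationary field:
\[
\E[Y(0,0)Y(x,t)]=\int_{(-\pi,\pi]^2}e^{\mathrm i(px+qt)}S_Y(dp,dq).
\]
Since $S_Y(U)^{1/2}$ is the norm of a spectral projection of $Y$, for every Borel set $U$ we have
\begin{equation}\label{eq:lip}
\big|S_Y(U)^{1/2}-S_{Y'}(U)^{1/2}\big|\leq\|Y-Y'\|.
\end{equation}
Let $Y^\dagger$ be the observable obtained from $Y$ by exchanging the two lattice directions. Then $S_{Y^\dagger}$ is the image of $S_Y$ under $(p,q)\mapsto(q,p)$.

If $Y$ depends only on the row $\Z\times\{0\}$, the spectral theorem gives a finite positive measure $\nu_Y$ on $(-\pi,\pi]\times[0,1]$ such that
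\begin{equation}\label{eq:spectral}
\E[Y(0,0)Y(x,t)]=\int e^{\mathrm ipx}\lambda^{|t|}\nu_Y(dp,d\lambda),\qquad S_Y(dp,dq)=\int_\lambda\Pk_\lambda(dq)\,\nu_Y(dp,d\lambda).
\end{equation}
Here $\Pk_\lambda$ is the probability measure on the circle with Fourier coefficients $\lambda^{|t|}$.

\begin{lemma}\label{lem:poisson}
For all $\lambda\in[0,1]$, the following hold.
\begin{enumerate}
\item[(i)] On $\{q\neq0\}$, one has $\Pk_\lambda(dq)\leq2(1-\lambda)(q^{-2}+1)\frac{dq}{2\pi}$.
\item[(ii)] For $0<\eta\leq1/4$ and $0<|p|\leq\pi$,
\[
1-6\eta^2\leq\frac{1+3|p|}{4|p|}\,2(1-\lambda)+\frac\pi{4\eta}\,\Pk_\lambda\big(|q|\leq\eta|p|\big).
\]
\item[(iii)] For $t\geq1$, one has $\lambda^t\leq2\Pk_\lambda(|q|\leq1/t)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The case $\lambda=1$ is clear, so assume $\lambda<1$. Put $\omega=2-2\cos q$. The density of $\Pk_\lambda$ with respect to $dq/2\pi$ is $(1-\lambda^2)/((1-\lambda)^2+\lambda\omega)$, and
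\[
(1-\lambda)^2+\lambda\omega\geq\frac{(1+\lambda)\omega}2-\frac{\omega^2}{16}\geq\frac{(1+\lambda)\omega}2\Big(1-\frac\omega8\Big).
\]
The density is therefore at most $2(1-\lambda)(\frac1\omega+\frac1{8-\omega})$, which gives (i).

Write $\lambda=e^{-E}$. Then $\Pk_\lambda$ is a wrapped Cauchy law, so $\Pk_\lambda(|q|\leq r)\geq\frac2\pi\arctan(r/E)$ for $r\leq\pi$. This gives (iii).

For (ii), let $y=E/|p|$ and recall that $1-e^{-E}\geq E/(1+E)$. If $y>3$, the first summand is at least $3/2$. If $y<1/4$, the second is at least $\arctan(4\eta)/(2\eta)\geq1$. In the remaining case, the first summand is at least $y/2$, and the second is at least $\arctan(\eta/y)/(2\eta)\geq(1-6\eta^2)/(2y)$. We conclude using $y+1/y\geq2$.
\end{proof}

The next lemma is the source of all our estimates. For linear $F$, it is the usual Gaussian domination bound.

\begin{lemma}[Gaussian domination for polynomials]\label{lem:domination}
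Let $F$ be a real polynomial in the coordinates of finitely many spins of the row $\Z\times\{0\}$. Then, summing over multi-indices,
\[
\E\big[(F-\tau_{(0,1)}F)^2\big]\leq\sum_{\alpha\neq0}\frac{\E[(\partial^\alpha F)^2]}{\alpha!\,\beta^{|\alpha|}}.
\]
\end{lemma}
\begin{proof}
It suffices to work on a torus of side $2\ell$. Let $\sigma,\sigma'\in\R^{2\ell D}$ be the configurations on rows $0$ and $1$. Their joint density is proportional to $K(\sigma,\sigma')R(\sigma,\sigma')$, where $K(\sigma,\sigma')=e^{\beta\sigma\cdot\sigma'}$ and $R$ is the kernel of the operator $V(KV)^{2\ell-1}$. Here $V$ is multiplication by the positive weight of a single row. Both $K$ and $R$ are positive semi-definite kernels.

Equip real power series in $z\in\R^{2\ell D}$ with the inner product $\langle z^\alpha,z^{\alpha'}\rangle=\mathbf 1_{\alpha=\alpha'}\,\alpha!\,\beta^{-|\alpha|}$. The functions $e_\sigma(z)=e^{\beta\sigma\cdot z}$ satisfy $\langle u,e_\sigma\rangle=u(\sigma)$. Since $F(z)e_\sigma(z)=F(\beta^{-1}\partial_\sigma)e_\sigma(z)$, the Leibniz rule yields
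\[
\langle Fe_\sigma,Fe_{\sigma'}\rangle=F(\beta^{-1}\partial_\sigma)\big[F(\sigma)e^{\beta\sigma\cdot\sigma'}\big]=K(\sigma,\sigma')\sum_\alpha\frac{\partial^\alpha F(\sigma)\,\partial^\alpha F(\sigma')}{\alpha!\,\beta^{|\alpha|}}.
\]
Hence the vectors $u_\sigma:=(F-F(\sigma))e_\sigma$ have Gram kernel
\[
\langle u_\sigma,u_{\sigma'}\rangle=K(\sigma,\sigma')\bigg[\sum_{\alpha\neq0}\frac{\partial^\alpha F(\sigma)\,\partial^\alpha F(\sigma')}{\alpha!\,\beta^{|\alpha|}}-\big(F(\sigma)-F(\sigma')\big)^2\bigg].
\]
The product of this kernel with $R$ is positive semi-definite, so its integral is non-negative. In other words, the bracket has non-negative expectation. The Cauchy--Schwarz inequality and translation invariance finish the proof.
\end{proof}

\section{Fluctuations of block spins}\label{sec:fluct}

The goal of this section is to control the block spins of level $j$ inside one block of level $j+1$. No curvature assumption is needed here.

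We fix $j$, take $L=L_j$ in the notation $Y(x,t)$, and abbreviate $X=X_j$ and $\Gamma=\Gamma_j$. We also set
\[
AY:=\frac1n\sum_{i=0}^{n-1}Y(i),\qquad a(p):=\frac1n\sum_{i=0}^{n-1}e^{\mathrm ipi}.
\]
Let $g:\R^D\to\R$, $h:\R^D\to\R^k$ and $w:\R^k\to\R$ be fixed smooth functions, and define
\[
Z:=A\big(h(X)\big),\qquad H:=\nabla g(X)\cdot\Gamma\,\nabla g(X).
\]

Our first result says that block averages vary slowly, and that horizontal and vertical blocks give the same answer.

\begin{proposition}[Slow variation]\label{prop:slow}
For every $j$ and $h$,
\[
\text{(a)}\quad\|X-X^\dagger\|\to0,\qquad\qquad\text{(b)}\quad\max_{|x|,|t|\leq n}\|Z(x,t)-Z^\dagger\|\to0.
\]
\end{proposition}

The second result is the Poincar\'e inequality. The weight $w$ will allow us to conclude that it holds for a typical block, and not only on average.

\begin{proposition}[Poincar\'e inequality inside a block]\label{prop:poincare}
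For every $j$, $g$, $h$ and $w$,
\[
\limsup_{\beta\to\infty}\E\Big[w(Z)^2\Big(A\big(g(X)^2\big)-\big(Ag(X)\big)^2-\frac\delta{2\pi}AH\Big)\Big]\leq0.
\]
\end{proposition}

The key input for both is the following bound, proved in Subsection \ref{sub:key}.

\begin{lemma}\label{lem:key}
Let $Y:=w(Z)g(X)$ and $\D:=\E[w(Z)^2H]$. For every $\varepsilon>0$ and all sufficiently large $\beta$, there exist a row observable $\tilde Y$ with $|\tilde Y-Y|\leq\varepsilon$ and a function $b\geq0$ with $\int b(p)\,dp\leq C_\varepsilon/n$, such that
\begin{equation}\label{eq:key}
\int_\lambda2(1-\lambda)\,\nu_{\tilde Y}(dp,d\lambda)\leq\frac{\D+\varepsilon+b(p)}\beta\,\frac{dp}{2\pi}.
\end{equation}
\end{lemma}

Note that $\D$ is bounded uniformly in $\beta$. By \eqref{eq:spectral} and Lemma \ref{lem:poisson}(i), the bound \eqref{eq:key} implies
\begin{equation}\label{eq:density}
S_{\tilde Y}(dp,dq)\leq(q^{-2}+1)\,\frac{\D+\varepsilon+b(p)}\beta\,\frac{dp\,dq}{(2\pi)^2}\qquad\text{on }\{q\neq0\}.
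\end{equation}

\subsection{Slow variation and the Poincar\'e inequality}

\begin{proof}[Proof of Proposition \ref{prop:slow} assuming Lemma \ref{lem:key}]
Statement (a) is trivial for $j=0$. Statement (b) at level $j$, with $h$ the identity, gives (a) at level $j+1$, because $\Phi$ is Lipschitz. It remains to deduce (b) from (a).

We may assume that $h$ is scalar. Let $Y=h(X)$, so that $\|Y-Y^\dagger\|\to0$ by (a). We may then replace $Z^\dagger=n^{-1}\sum_{i<n}Y^\dagger(0,i)$ by $n^{-1}\sum_{i<n}Y(0,i)$. The squared norm to be estimated becomes
\[
\int\big|e^{\mathrm i(px+qt)}a(p)-a(q)\big|^2S_Y(dp,dq).
\]
Fix $K\geq1$. We have $|1-a(p)|\leq n|p|$ and $|a(p)|\leq\pi/(n|p|)$. Thus the integrand is at most $C/K^2$ when $|p|,|q|\leq1/(Kn)$, and also when $|p|,|q|\geq K/n$. The remaining frequencies lie in
\[
U:=\{|p|<K/n,\ |q|>1/(Kn)\}
\]
or in its transpose $U^\dagger$.

Apply Lemma \ref{lem:key} with $w=1$ and $g=h$. By \eqref{eq:density}, $S_{\tilde Y}(U)\leq C_\varepsilon K^2/\beta\to0$. Since $\varepsilon$ is arbitrary, \eqref{eq:lip} gives $S_Y(U)\to0$. By \eqref{eq:lip} again, $S_Y(U^\dagger)=S_{Y^\dagger}(U)\to0$. We conclude by letting $K\to\infty$.
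\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:poincare} assuming Lemma \ref{lem:key}]
Let $Y=w(Z)g(X)$. Passing to a subsequence, we may assume that $\D$ converges to some $\D_\infty$. By Proposition \ref{prop:slow}, $\|Y-Y^\dagger\|\to0$, and $\|w(Z(i))-w(Z)\|\to0$ uniformly in $0\leq i<n$. The second fact and stationarity show that $\E[w(Z)^2AH]\to\D_\infty$, and that
\begin{align*}
\E\Big[w(Z)^2\Big(A\big(g(X)^2\big)-\big(Ag(X)\big)^2\Big)\Big]&=\E\big[A(Y^2)-(AY)^2\big]+o(1)\\
&=\int\big(1-|a(p)|^2\big)\,d\nu_Y+o(1).
\end{align*}
We have $1-|a(p)|^2\leq\min(1,n^2p^2)$. It therefore suffices to show that, for each fixed $K\geq1$,
\begin{equation}\label{eq:window}
\limsup\nu_Y(p\in I)\leq\frac{\delta\,\D_\infty}{2\pi},\qquad\text{where }I:=\{1/(Kn)<|p|\leq\pi\}.
\end{equation}

Take $\tilde Y$ from Lemma \ref{lem:key}. Fix $\eta\in(0,1/4]$ and consider the cone $W:=\{p\in I,\ |q|\leq\eta|p|\}$. Integrating Lemma \ref{lem:poisson}(ii) against $\nu_{\tilde Y}$ and using \eqref{eq:key}, we get
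\begin{equation}\label{eq:two}
(1-6\eta^2)\,\nu_{\tilde Y}(p\in I)\leq\frac1\beta\int_I\frac{1+3|p|}{4|p|}\big(\D+\varepsilon+b(p)\big)\frac{dp}{2\pi}+\frac\pi{4\eta}S_{\tilde Y}(W).
\end{equation}
Now $\int_I|p|^{-1}dp=2\delta\beta+O(1)$, while $\int_I|p|^{-1}b(p)\,dp\leq KC_\varepsilon$. Hence the first summand converges to $(\D_\infty+\varepsilon)\delta/(4\pi)$.

To treat the second summand we use vertical blocks. The transpose of \eqref{eq:density} gives
\[
S_{\tilde Y^\dagger}(W)\leq\frac1\beta\int_I(p^{-2}+1)\Big(2\eta|p|(\D+\varepsilon)+\frac{C_\varepsilon}n\Big)\frac{dp}{(2\pi)^2}\longrightarrow\frac{(\D_\infty+\varepsilon)\,\eta\,\delta}{\pi^2}.
\]
Moreover, $\|\tilde Y-Y\|\leq\varepsilon$ and $\limsup\|\tilde Y-\tilde Y^\dagger\|\leq2\varepsilon$. We insert these bounds into \eqref{eq:two} by means of \eqref{eq:lip}, and let $\varepsilon\to0$. This yields
\[
(1-6\eta^2)\limsup\nu_Y(p\in I)\leq\frac{\delta\,\D_\infty}{4\pi}+\frac{\delta\,\D_\infty}{4\pi}.
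\]
Letting $\eta\to0$ proves \eqref{eq:window}.
\end{proof}

\subsection{Proof of the key input}\label{sub:key}

\begin{proof}[Proof of Lemma \ref{lem:key}]
Replace $\Phi,g,h,w$ by polynomials that approximate them in $C^1$ on large balls, and denote the resulting objects with tildes. By Lemma \ref{lem:poly}(i), we can arrange that, for all $\beta$,
\[
|\tilde Y-Y|\leq\varepsilon,\qquad \tilde\D:=\E\big[\tilde w(\tilde Z)^2\tilde H\big]\leq\D+\varepsilon/4.
\]
From now on, constants may depend on these polynomials.

Let $f:\Z\to\R$ be finitely supported. Put $\hat f(p)=\sum_xf(x)e^{\mathrm ipx}$, $|f|_2^2=\sum_xf(x)^2$ and $F=\sum_xf(x)\tilde Y(x)$. Since $1-T^L\leq L(1-T)$, Lemma \ref{lem:domination} gives
\begin{equation}\label{eq:fsum}
\int|\hat f(p)|^2\,2(1-\lambda)\,d\nu_{\tilde Y}=\E\big[(F-\tau_{(0,L)}F)^2\big]\leq\frac L\beta\sum_z\E\big[|\partial_zF|^2\big]+\frac L{\beta^2}\sum_{|\alpha|\geq2}\E\big[(\partial^\alpha F)^2\big].
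\end{equation}
If the site $z$ belongs to the block of $\tilde X(i)$, the chain rule yields
\begin{equation}\label{eq:chain}
\partial_zF=\Big(f(i)\,\tilde w(\tilde Z(i))\,\nabla\tilde g(\tilde X(i))+D\tilde h(\tilde X(i))^{\mathsf T}r(i)\Big)^{\mathsf T}\partial_z\tilde X(i),
\end{equation}
where
\[
r(i):=\frac1n\sum_{x=i-n+1}^if(x)\,\zeta(x),\qquad \zeta:=\tilde g(\tilde X)\,\nabla\tilde w(\tilde Z).
\]

We first bound the higher derivatives. By \eqref{eq:chain} and Lemma \ref{lem:poly}(ii),
\[
\cn{\partial_zF}\leq\frac CL\Big(|f(i)|+\frac1n\sum_{x=i-n+1}^i|f(x)|\Big).
\]
The degree of $F$ is bounded and so are the spins. Hence
\[
\sum_{|\alpha|\geq2}(\partial^\alpha F)^2\leq C\sum_z\cn{\partial_zF}^2\leq\frac CL|f|_2^2,
\]
and the last term of \eqref{eq:fsum} is at most $C\beta^{-2}|f|_2^2$.

We turn to the first derivatives. Square \eqref{eq:chain} and sum over $z$ in the block, which produces the bounded matrix $\tilde\Gamma(i)/L$. Using $(u+u')^2\leq(1+\theta)u^2+(1+\theta^{-1})u'^2$ with $\theta$ small, we obtain
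\[
L\sum_z\E\big[|\partial_zF|^2\big]\leq(\D+\varepsilon/2)\,|f|_2^2+C\sum_i\E\big[|r(i)|^2\big].
\]
Let $\nu_\zeta$ be the sum of the measures \eqref{eq:spectral} over the coordinates of $\zeta$. By Parseval's identity,
\[
\sum_i\E\big[|r(i)|^2\big]=\int|\hat f(p)|^2\,b_0(p)\,\frac{dp}{2\pi},\qquad b_0(p):=\int|a(p-p')|^2\,\nu_\zeta(dp',d\lambda).
\]
Furthermore, $\int b_0(p)\frac{dp}{2\pi}=\E[|\zeta|^2]/n\leq C/n$.

Set $b=Cb_0$. For large $\beta$, we have shown that \eqref{eq:key} holds when tested against $|\hat f|^2$ with $f$ real. Both measures are even in $p$, so it also holds for complex $f$. The functions $|\hat f|^2$ are uniformly dense among non-negative continuous functions on the circle, and \eqref{eq:key} follows.
\end{proof}

\section{Freezing of block spins}\label{sec:freezing}

The goal of this section is to prove Theorem \ref{thm:freezing}, whose curvature assumptions are now in force. The remaining ingredient is deterministic. It describes one step of averaging and projecting, and is proved in Subsection \ref{sub:geometry}.

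\begin{lemma}[One renormalisation step]\label{lem:geometry}
There exist $v_0,C_0>0$, depending only on $\M$, with the following property. Let $0<v\leq v_0$, and let $\mu$ be a probability measure on $\M$ such that
\begin{equation}\label{eq:PI}
\Var_\mu(g)\leq v\,\mu(\nabla g\cdot\Pi\,\nabla g)\qquad\text{for all smooth }g:\R^D\to\R.
\end{equation}
Let $m$ be the mean of $\mu$. Then $u:=\Phi(m)$ belongs to $\M$, and
\[
D\Phi(m)\,\mu(\Pi)\,D\Phi(m)^{\mathsf T}\leq\big(1+\kappa v+C_0v^{3/2}\big)\,\Pi(u).
\]
\end{lemma}

\subsection{The running temperature}

Given $s<2\pi/\kappa$, choose $\theta>0$ such that $(\kappa+\theta)s<2\pi$. For $J\in\mathbb N$, set $\delta:=s/J$ and
\[
\gamma_j:=\Big(1-\frac{(\kappa+\theta)j\delta}{2\pi}\Big)^{-1},\qquad v_j:=\frac{\gamma_j\delta}{2\pi},\qquad0\leq j\leq J.
\]
The number $\gamma_J$ does not depend on $J$. We may therefore fix $J$ so large that $v_j\leq v_0$ and $C_0\sqrt{v_j}\leq\theta$ for all $j\leq J$. Then, for $j<J$,
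\begin{equation}\label{eq:euler}
\gamma_j\big(1+\kappa v_j+C_0v_j^{3/2}\big)\leq\frac{\gamma_j}{1-(\kappa+\theta)v_j}=\gamma_{j+1}.
\end{equation}

\begin{proposition}\label{prop:running}
For each $0\leq j\leq J$, there are random variables $\epsilon_j\geq0$, converging to $0$ in probability, such that
\[
\dist(X_j,\M)\leq\epsilon_j,\qquad\Gamma_j\leq\gamma_j\,\Pi(X_j)+\epsilon_j\,\Id.
\]
\end{proposition}
\begin{proof}[Proof assuming Lemma \ref{lem:geometry}]
For $j=0$, this holds with $\epsilon_0=0$. Assume the statement for some $j<J$. Taking $\epsilon_j$ minimal, it is bounded, so $\E[A\epsilon_j]=\E[\epsilon_j]\to0$.

Let $\mu_\beta$ be the empirical measure of $X_j(0),\dots,X_j(n-1)$. These random measures are supported in a fixed compact set. It suffices to prove the statement for $j+1$ along any subsequence on which $\mu_\beta$ converges in law, say to $\mu$. By the induction hypothesis, $\mu$ is almost surely supported on $\M$.

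We claim that $\mu$ almost surely satisfies \eqref{eq:PI} with $v=v_j$. Fix $g$ and let
\[
\Delta(\mu):=\Var_\mu(g)-v_j\,\mu(\nabla g\cdot\Pi\,\nabla g).
\]
This is a polynomial in $\mu(h)$, where $h:=(g,\,g^2,\,\nabla g\cdot\Pi\,\nabla g)$. Choose $w$ so that $w(\mu(h))=\chi(\Delta(\mu))$, where $\chi$ is smooth, positive on $(0,\infty)$ and zero elsewhere. In the notation of Section \ref{sec:fluct}, $Z=\mu_\beta(h)$, and the induction hypothesis gives
\[
AH\leq\gamma_j\,\mu_\beta(\nabla g\cdot\Pi\,\nabla g)+C\,A\epsilon_j.
\]
Proposition \ref{prop:poincare} now implies $\E[\chi(\Delta(\mu))^2\Delta(\mu)]\leq0$. Hence $\Delta(\mu)\leq0$ almost surely. Applying this to a countable $C^1$-dense family of functions $g$ proves the claim.

The mean of $\mu_\beta$ is $M_{j+1}$. By \eqref{eq:recursion} and the induction hypothesis,
\[
\Gamma_{j+1}\leq\gamma_j\,D\Phi(M_{j+1})\,\mu_\beta(\Pi)\,D\Phi(M_{j+1})^{\mathsf T}+C\,(A\epsilon_j)\,\Id.
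\]
For a probability measure $\mu'$ with mean $m'$, consider $\dist(\Phi(m'),\M)$ and the positive part of the largest eigenvalue of
\[
\gamma_j\,D\Phi(m')\,\mu'(\Pi)\,D\Phi(m')^{\mathsf T}-\gamma_{j+1}\,\Pi(\Phi(m')).
\]
Both are continuous functions of $\mu'$. By the claim, Lemma \ref{lem:geometry} and \eqref{eq:euler}, both vanish almost surely at $\mu'=\mu$. Their values at $\mu_\beta$ therefore converge to $0$ in probability, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:freezing}]
Since $X_J$ is bounded, the first convergence follows from Proposition \ref{prop:running}. For the second, apply Proposition \ref{prop:slow}(b) at level $J-1$ with $h$ the identity. Then $Z=M_J$, and its translates by $(L,0)$ and $(0,L)$ are $Z(n,0)$ and $Z(0,n)$. It remains to use that $\Phi$ is Lipschitz.

Under the additional assumptions, $\E[X_J]$ is fixed by the symmetry group, so it vanishes. Moreover, $\E[|X_J|^2]$ is bounded away from $0$. Summing over coordinates,
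\[
\frac{\langle X_J,T^LX_J\rangle}{\langle X_J,X_J\rangle}=1-\frac{\E[|X_J-\tau_{(0,L)}X_J|^2]}{2\,\E[|X_J|^2]}\longrightarrow1.
\]
Hence the norm of $T^L$ on the orthogonal complement of the constants tends to $1$, and the gap is $o(1/L)$.
\end{proof}

\subsection{Proof of the geometric ingredient}\label{sub:geometry}

\begin{proof}[Proof of Lemma \ref{lem:geometry}]
All implicit constants depend only on $\M$, and $y$ denotes the integration variable of $\mu$.

Applying \eqref{eq:PI} to linear functions shows that the covariance matrix of $\mu$ is at most $v\,\Id$. In particular, $\dist(m,\M)^2\leq\mu(|y-m|^2)\leq Dv$. For small $v$, the point $u$ is thus the nearest point of $\M$ to $m$, and $\mu(|y-u|^2)=O(v)$. Applying \eqref{eq:PI} to $g(y)=|y-u|^2$ gives $\mu(|y-u|^4)=O(v^2)$. Consequently,
\[
\mu(|y-u|^3)=O(v^{3/2}).
\]
Let $\bar y:=\Pi(u)(y-u)$. Since $m-u$ is normal to $\M$ at $u$, the vector $\bar y$ is centred, and
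\begin{equation}\label{eq:cov}
\mu(\bar y\,\bar y^{\mathsf T})\leq v\,\Pi(u).
\end{equation}

Let $\II$ be the second fundamental form of $\M$ at $u$. Uniformly in $y\in\M$, for $e\in T_u\M$,
\begin{align*}
y-u&=\bar y+\tfrac12\II(\bar y,\bar y)+O(|y-u|^3),\\
|\Pi(y)e|^2&=|e|^2-|\II(e,\bar y)|^2+O(|e|^2|y-u|^3).
\end{align*}
Integrating the first expansion gives
\[
m-u=\tfrac12\mu\big(\II(\bar y,\bar y)\big)+O(v^{3/2})=O(v).
\]
The derivative of the nearest-point projection is $D\Phi(m)=(\Id-B)^{-1}\Pi(u)$. Here $B$ is the shape operator on $T_u\M$, defined by $e\cdot Be'=(m-u)\cdot\II(e,e')$. The matrix $D\Phi(m)$ is symmetric and vanishes on normal vectors, so it suffices to test the desired inequality on a unit vector $e\in T_u\M$.

We have $D\Phi(m)e=e+Be+O(v^2)\in T_u\M$. The second expansion then yields
\begin{align*}
\mu\big(|\Pi(y)D\Phi(m)e|^2\big)&=1+2(m-u)\cdot\II(e,e)-\mu\big(|\II(e,\bar y)|^2\big)+O(v^{3/2})\\
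&=1+\mu\big(\II(e,e)\cdot\II(\bar y,\bar y)-|\II(e,\bar y)|^2\big)+O(v^{3/2}).
\end{align*}
By the Gauss equation, the last integrand is the sectional curvature of the plane spanned by $e$ and $\bar y$, multiplied by $|e\wedge\bar y|^2$. As a function of $\bar y$, it is a non-negative quadratic form on $T_u\M$ with trace $\operatorname{Ric}(e,e)\leq\kappa$. By \eqref{eq:cov}, its integral is at most $\kappa v$.
\end{proof}

\section{Order of the spins}\label{sec:order}

In this section we return to the spin $O(N)$ model and prove Theorem \ref{thm:order}. The block spin $X_J$ is a nonlinear observable, so its order has to be transferred to the two-point function. For this we use the following consequence of ferromagnetism. Call a monomial in the spin coordinates \emph{odd} if its total degree in the first coordinates $(\sigma_z^1)_z$ is odd.

\begin{lemma}\label{lem:ising}
Let $Q$ and $Q'$ be odd monomials with coefficient one and degree at most $d$, in the spins of rows $0$ and $t\geq1$ respectively. Then
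\[
|\E[QQ']|\leq\frac{d^2}N\,G(0,t).
\]
\end{lemma}
\begin{proof}
Work first on a torus. Condition on $(|\sigma_z^1|)_z$ and on all the other coordinates. The signs $\varsigma_z$ of the $\sigma_z^1$ then form a ferromagnetic Ising model, whose expectation we denote by $\langle\cdot\rangle$.

Let $U$ and $U'$ be the sets of sites at which $\sigma_z^1$ has an odd exponent in $Q$ and $Q'$ respectively. Both have odd cardinality. In the random-cluster representation \cite{Gri}, $\langle\prod_{z\in U\cup U'}\varsigma_z\rangle$ is the probability that every cluster meets $U\cup U'$ in an even number of sites. This event forces a connection between $U$ and $U'$. Since all coordinates are bounded by one,
\[
|\E[QQ']|\leq\sum_{z\in U,\,z'\in U'}\E\big[|\sigma_z^1||\sigma_{z'}^1|\langle\varsigma_z\varsigma_{z'}\rangle\big]=\frac1N\sum_{z\in U,\,z'\in U'}G(z'-z).
\]
This inequality passes to periodic states. Finally, \eqref{eq:spectral} with $L=1$ gives $G(x,t)\leq G(0,t)$ for all $x\in\Z$.
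\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:order}]
Apply Theorem \ref{thm:freezing} with $\M=\mathbb S^{N-1}$ and $\kappa=N-2$. Together with $O(N)$ invariance, it gives
\[
\E\big[X_J^1\,\tau_{(0,L)}X_J^1\big]\to1/N.
\]
By Lemma \ref{lem:poly}(i), choose $\tilde\Phi$ so that $|\tilde X_J-X_J|\leq1/(10N)$. After symmetrising, we may assume that $\tilde\Phi$ commutes with the reflection of the first coordinate. Then $\tilde X_J^1$ is a linear combination of odd monomials. By Lemma \ref{lem:poly}(ii), its degree $d$ and its norm $\cn{\tilde X_J^1}$ are bounded independently of $\beta$. Since $|X_J|\leq1$, Lemma \ref{lem:ising} shows that, for large $\beta$,
\[
\frac1{2N}\leq\E\big[\tilde X_J^1\,\tau_{(0,L)}\tilde X_J^1\big]\leq\frac{d^2}N\,\cn{\tilde X_J^1}^2\,G(0,L).
\]
Thus there is $c=c(N,s)>0$ such that
\begin{equation}\label{eq:axis}
G(0,L)\geq2c.
\end{equation}
The choice of periodic states was arbitrary, so \eqref{eq:axis} holds for all of them once $\beta$ is large enough.

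It remains to leave the axis. Let $\nu$ and $S$ be the measures in \eqref{eq:spectral} on the original lattice, summed over the $N$ coordinates of $\sigma_0$. Then $G(0,t)=\int\lambda^t\,d\nu$ is non-increasing in $t\geq0$. Lemma \ref{lem:domination} for linear $F$, Lemma \ref{lem:poisson}(i) and the symmetry between the two axes give the infrared bound
\[
S(dp,dq)\leq\frac N\beta\,(p^{-2}+1)\,\frac{dp\,dq}{(2\pi)^2}\qquad\text{on }\{p\neq0\}.
\]
Hence, by Lemma \ref{lem:poisson}(iii), for $1\leq|x|\leq t$,
\[
G(0,t)-G(x,t)=\int(1-\cos px)\,\lambda^t\,d\nu\leq2\int_{|q|\leq1/t}(1-\cos px)\,dS\leq\frac{C|x|}{\beta t}\leq\frac C\beta.
\]
Combined with \eqref{eq:axis} and lattice symmetry, this shows that $G\geq2c-C/\beta\geq c$ on $[-L,L]^2$ for large $\beta$. Since $L\geq e^{s\beta}$, the first statement follows.

Finally, $\nu$ is a probability measure. Jensen's inequality therefore gives $G(0,t)\geq G(0,L)^{t/L}\geq c^{t/L}$ for $t\geq L$, so that
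\[
\xi\geq\frac{e^{s\beta}}{\log(1/c)}.
\]
As $s<2\pi/(N-2)$ was arbitrary, the proof is complete.
\end{proof}

\end{document}
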